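\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
 \newtheorem{theorem}{Theorem}[section]
 \newtheorem{proposition}[theorem]{Proposition}
 \newtheorem{lemma}[theorem]{Lemma}
 \newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
 \newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
 \newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Prym}{Prym}

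\begin{document}

\title[The moduli stack of abelian fourfolds]{Stable rationality of the moduli
stack of abelian fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the total space of the Hodge bundle on the moduli stack $\cA_4$ of
principally polarized abelian fourfolds is rational over $\QQ$, and so is the
universal abelian fourfold. Hence $\cA_4$ satisfies weak approximation, and every
principally polarized abelian fourfold over $\FF_p$ lifts to $\QQ$.
\end{abstract}

\maketitle

\section{Introduction}\label{sIntro}

Let $\cA_g$ be the moduli stack of principally polarized abelian varieties of
dimension $g$, let $A_g$ be its coarse moduli space, and let $X_g$ be the
universal abelian variety, by which we mean the coarse moduli space of pairs
$(A,\alpha)$ with $\alpha\in A$. It is an old problem to decide how close these
spaces are to being rational when $g$ is small. For $g\le 4$ the following is
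known:

\begin{itemize}
\item
$A_2$ is rational over $\QQ$ (\cite{Igusa}); $A_3$ is rational over $\CC$
(\cite{Kat}) and stably rational over $\QQ$ (\cite{LS}).
\item
$A_4$ is unirational over $\CC$ (\cite{Cle}) and over $\QQ$ (\cite{LS}).
\item
$X_4$ is unirational over $\CC$ (\cite{Ver}).
\item
For $g\le 3$ the stack $\cA_g$ satisfies weak approximation, so that every
principally polarized abelian variety of dimension $g$ over $\FF_p$ lifts to
$\QQ$ (\cite{LS}).
\end{itemize}

Verra asks in \cite{Ver} for which $g$ the variety $X_g$ is rational. Loughran and
Sankaran show that the Bombieri--Lang conjecture rules out lifting for $g\ge 7$.
They leave weak approximation for $\cA_4$ open, and point out that it would not
follow formally from weak approximation for $A_4$ (\cite{LS}, \S 1.4). Here we
prove that $X_4$ is rational over $\QQ$, and that the stack $\cA_4$ is stably
rational over $\QQ$, in the sense that the total space of its Hodge bundle is
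birational to $\PP^{14}$. This is Theorem \ref{tMain}. Weak approximation and
lifting in dimension four follow (Corollary \ref{cArithmetic}). We do not decide
whether the coarse space $A_4$ is stably rational; see Remark \ref{rCoarse}.

\

In Section \ref{sCoble} we write down Coble's model $Z\subset\PP^9$ of the moduli
space of marked cubic surfaces, in coordinates adapted to one of the $27$ lines.
In these coordinates one sees that $Z$ is Legendrian for a symplectic form which
the Weyl group $W(E_6)$ preserves up to scalars.

\

In Section \ref{sDegeneracy} we attach to a Lagrangian subspace a curve on the
quintic del Pezzo surface with a line bundle of order two. This is a variant of
the classical link between symmetric determinants and points of order two (see
\cite{Bea00}); Prym curves on this surface were also used in \cite{FV}. The curve
acquires a node when the subspace meets $Z$, and a cusp when it is tangent to $Z$.

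\

In Section \ref{sTetragonal} we compare the action of $W(E_6)$ with Donagi's
\emph{tetragonal construction}. The role of triality and of $W(E_6)$ in the fibres
of the Prym map, and the appearance of cubic surfaces over $X_4$, were discovered
by Donagi and Izadi (\cite{Don}, \S 4, and \cite{Iza}).

\

In Section \ref{sApplications} we deduce that the nodal and the cuspidal locus,
taken modulo $W(E_6)$, are birational to $X_4$ and to the projectivized Hodge
bundle. Both are fibred over the moduli space of cubic surfaces, and the
\emph{no-name lemma} (\cite{BK}) shows that they are rational. We work over $\CC$
and return to the field of definition at the end.

\section{The Coble Fourfold: Symplectic Structure}\label{sCoble}

Let $M=M_{0,5}$, and let $\Sigma=\overline{M}_{0,5}$ be the quintic del Pezzo
surface; its automorphism group is $S_5$. A point $x\in M$ is represented by
pairwise independent vectors $p_1,\dots,p_5\in\CC^2$. We put
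$[jk]=\det(p_j,p_k)$ and usually take $p_j=(\lambda_j,1)$. For $i=1,\dots,5$ let
$V_i$ be a copy of the plane $\{c\in\CC^3 : c^1+c^2+c^3=0\}$, and set
\begin{gather*}
c_i=\bigl([jk][lm],\ [jl][mk],\ [jm][kl]\bigr)\in V_i,\\
\omega_i(c,\tilde c)=(-1)^{i-1}(c^1\tilde c^2-c^2\tilde c^1),
\end{gather*}
where $j<k<l<m$ are the indices different from $i$. The cross ratios $[c_i]$
extend to the five conic bundles $\pi_i\colon\Sigma\to\PP(V_i)$, which together
embed $\Sigma$ in $\prod\PP(V_i)$. Their fibre classes satisfy $\sum F_i=-2K_\Sigma$
and $F_i\cdot F_j=1$ for $i\ne j$. Put
\[
V=\bigoplus_{i=1}^5V_i,\qquad \omega=\sum_{i=1}^5\omega_i,\qquad
\ell(x)=\bigoplus_{i=1}^5\pi_i(x)\subset V .
\]
Then $\ell$ is a Lagrangian subbundle of $V\otimes\cO_\Sigma$ with quotient
$\bigoplus\cO(F_i)$. For $z\in\ell(x)$ let
\[
\theta_x(z)=\omega(z,d\tilde z)\in T_x^{\vee}\Sigma,
\]
where $\tilde z$ is a local section of $\ell$ through $z$. This is independent of
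the choice of $\tilde z$, and quadratic in $z$.

\begin{lemma}\label{lTheta}
Let $x\in M$ and $z=\sum y_ic_i\in\ell(x)$. Then $\theta_x(z)=0$ if and only if
there is a polynomial $g$ of degree at most $2$ with $y_i^2=g(\lambda_i)$ for all
$i$.
\end{lemma}

\begin{proof}
For four points $\lambda_1,\dots,\lambda_4$ one has
\[
c^1dc^2-c^2dc^1=\prod_{j<k}(\lambda_j-\lambda_k)\cdot
\sum_j\frac{d\lambda_j}{\prod_{k\ne j}(\lambda_j-\lambda_k)} ,
\]
since both sides are alternating and the coefficient of $d\lambda_1$ is
$[23][24][34]$ on each. Returning to five points, put
$P(T)=\prod(T-\lambda_i)$ and $D=\prod_{j<k}(\lambda_j-\lambda_k)$. We get
\begin{equation}\label{eTheta}
\theta_x(z)=D\sum_j\Bigl(\sum_i\frac{y_i^2(\lambda_j-\lambda_i)}{P'(\lambda_i)}\Bigr)
\frac{d\lambda_j}{P'(\lambda_j)} .
\end{equation}
This vanishes if and only if
$\sum y_i^2/P'(\lambda_i)=\sum\lambda_iy_i^2/P'(\lambda_i)=0$. By Lagrange's
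formula this says that the polynomial interpolating the $y_i^2$ has degree at most
$2$.
\end{proof}

\begin{definition}
$Z\subset\PP(V)$ is the closure of the set of $[z]$ with $z\in\ell(x)$, $x\in M$
and $\theta_x(z)=0$. For a smooth point $[z]\in Z$, we write $T_z\subset V$ for
the tangent space at $z$ of the cone over $Z$.
\end{definition}

For each $x\in M$ the condition defines a smooth intersection of two quadrics in
$\PP(\ell(x))$, so $Z$ is irreducible of dimension $4$. It spans $\PP(V)$, because
it is stable under changing the sign of any summand $V_i$ and dominates each
$\PP(V_i)$. By definition $\omega(z,dz)$ vanishes on the cone over $Z$. Therefore
$Z$ is \emph{Legendrian}: the spaces $T_z$ are Lagrangian.

The group $S_5$ acts linearly on $V$ by permuting the $p_j$, compatibly with its
action on $\Sigma$, and it multiplies $\omega$ by the sign character. Together
with the sign changes of the summands it generates a subgroup
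$W_0\subset\mathrm{PGL}(V)$ of order $2^4\cdot 5!=1920$.

Now recall that a marked cubic surface is the blow-up of six ordered points
$P_1,\dots,P_6\in\PP^2$ in general position. The group $W=W(E_6)$, of order
$51840=27\cdot1920$, acts faithfully on the moduli space $M^m$ of these by changing
the marking. Write $(ijk)=\det(P_i,P_j,P_k)$, and let $(1\cdots6)$ be the
determinant expressing that the points lie on a conic. We use the following
classical result (\cite{Cob}; see also \cite{Yos}, \cite{CGL}).

\begin{theorem}[Coble]\label{tCoble}
The forty products which arise, up to sign, from
\[
(123)(456)(1\cdots6)\quad\text{and}\quad(134)(234)(356)(456)(512)(612)
\]
by permuting the indices span a space of dimension $10$. The resulting map
$M^m\to\PP^9$ is equivariant for a linear action of $W$ on $\PP^9$.
\end{theorem}

\begin{proposition}\label{pCoble}
There is an embedding $W\subset\mathrm{PGL}(V)$ such that $Z$ is $W$-stable and
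$W$-equivariantly birational to $M^m$. The stabilizer in $W$ of one of the $27$
lines is $W_0$.
\end{proposition}

\begin{proof}
Choose coordinates $(p,y)\in\CC^2\oplus\CC$ in which $P_6=(0,1)$ and the conic
through $P_1,\dots,P_5$ is $y^2=g(p)$. Write $P_i=(p_i,y_i)$. Sending the
configuration to $[\sum y_ic_i]$ is independent of the choices, and by Lemma
\ref{lTheta} it gives a birational map $M^m\dashrightarrow Z$. The conic also has
the equation
\[
(12P)(34P)(135)(245)-(13P)(24P)(125)(345)=0 .
\]
The left side is $\kappa\,(y^2-g(p))$ for a constant $\kappa$, which changes at
most by a sign when $P_1,\dots,P_5$ are permuted. Differentiate at $P=P_1$ in the
direction $P_6$, and multiply by $(236)(456)=[23][45]$. This gives
\begin{align*}
2\kappa\,y_1[23][45]={}&(126)(236)(134)(135)(245)(456)\\
&-(136)(236)(124)(125)(345)(456).
\end{align*}
Up to sign, both terms are among Coble's products. So the ten independent
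coordinates of $\kappa\sum y_ic_i$ form a basis of Coble's space, and the first
claim follows from Theorem \ref{tCoble}.

Let $\Lambda$ be the line on the cubic surface which comes from the conic. The
pencil $|-K-\Lambda|$ consists of the lines through $P_6$ and induces on $\Lambda$
the involution $y\mapsto-y$. Its reducible members are $E_i+L_i$, $i\le5$, where
$E_i$ lies over $P_i$ and $L_i$ comes from $\overline{P_iP_6}$. The configuration
is determined by $\Lambda$, this involution, and the five points $E_i\cap\Lambda$.
The stabilizer $W(D_5)$ of $\Lambda$ permutes the pairs $\{E_i,L_i\}$ and
interchanges the lines within an even number of them. Such an interchange replaces
$y_i$ by $-y_i$, so $W(D_5)$ acts as $W_0$.
\end{proof}

Put $V'=V_1\oplus\dots\oplus V_4$ and $\omega'=\omega|_{V'}$. Fix
$\lambda_1,\lambda_2,\lambda_3$ and use $t=\lambda_4$, $a=\lambda_5$ as coordinates
on $\Sigma$. Then $t$ is a coordinate on $\PP(V_5)$. For general $t$ and $i\le4$,
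the map $p_5\mapsto c_i$ is a linear isomorphism from $R=\CC^2$ to $V_i$. We obtain
an identification, depending on $t$,
\begin{equation}\label{eTensor}
V'=R\otimes B,\qquad B=\CC^4,\qquad \omega'=\det\otimes\,q,
\end{equation}
where $q$ is a nondegenerate diagonal quadratic form. Under it
$\ell(x)\cap V'=(a,1)\otimes B$, and if $z\in\ell(x)$ has $V'$-component
$(a,1)\otimes b$, then
\begin{equation}\label{eVertical}
\theta_x(z)(\partial_a)=-q(b).
\end{equation}
Comparing with \eqref{eTheta}, we see that $q(b)=0$ if and only if
$b_i^2=g(\lambda_i)$, $i\le4$, for some $g$ of degree at most $2$. Write
$B=R'\otimes R''$ with $\dim R'=\dim R''=2$, so that $q$ is the determinant. Then
the fibre of $Z\dashrightarrow\PP(V_5)$ over $t$ projects onto a dense subset of the
Segre variety
\[
S_t=\{[r\otimes b]:q(b)=0\}=\PP(R)\times\PP(R')\times\PP(R'')\subset\PP(V').
\]

\begin{proposition}\label{pTau}
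$W$ is generated by $W_0$ and an element $\tau$ which preserves $V'$ and $V_5$ and
maps $S_t$ to $S_{\tau(t)}$ for general $t$. All elements of $W$ preserve $\omega$
up to scalars.
\end{proposition}

\begin{proof}
The lines $\Lambda,E_5,L_5$ form a tritangent plane. Let $\tau\in W$ preserve this
triple and move $\Lambda$. Since $W$ acts primitively on the $27$ lines, $\tau$ and
$W_0$ generate $W$. Let $\varepsilon\in W_0$ interchange $E_i$ and $L_i$ for all
$i\le4$. On the Picard group it is $+1$ on the span of the triple and $-1$ on the
orthogonal complement, so it commutes with $\tau$. The eigenspaces of $\varepsilon$
in $V$ are $V'$ and $V_5$. They have different dimensions, so $\tau$ preserves
both. As $\tau$ preserves $Z$, it maps $S_t$ to $S_{\tau(t)}$.

A linear map taking one such Segre variety to another is a tensor product of three
isomorphisms, up to a permutation of the factors. Hence
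$\tau^*\omega=\mu\omega'+\nu\omega_5$ for constants $\mu,\nu$. Now $Z$ is
Legendrian for both $\omega$ and $\tau^*\omega$. If $\mu\ne\nu$, then
$\omega_5(z,dz)$ would vanish on $Z$, and $Z\dashrightarrow\PP(V_5)$ would be
constant. So $\mu=\nu$.
\end{proof}

Thus $W$ acts on the Lagrangian Grassmannian $\LG(V)$.

\section{Degeneracy Loci: Nodes and Cusps}\label{sDegeneracy}

For $U\in\LG(V)$ consider the natural map
\[
\varphi_U\colon U\otimes\cO_\Sigma\longrightarrow\bigoplus_{i=1}^5\cO(F_i),
\]
whose kernel at $x$ is $U\cap\ell(x)$. Let $C_U$ be the zero scheme of its
determinant, a section of $\cO(-2K_\Sigma)$.

\begin{definition}
$U$ is \emph{admissible} if $C_U$ is an integral curve and
$\dim U\cap\ell(x)\le1$ for all $x\in\Sigma$.
\end{definition}

This is an open condition. By Kleiman's transversality theorem \cite{Kle}, a general
$U$ is admissible with $C_U$ smooth: the Lagrangians meeting a given one form a
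divisor, which is smooth where the intersection is a line, and the rest of which
has codimension $3$ in $\LG(V)$.

Let $U$ be admissible. The curve $C_U$ has arithmetic genus $6$ and dualizing sheaf
$\omega_{C_U}=\cO(-K_\Sigma)|_{C_U}$. Locally $\varphi_U$ can be written as
$\mathrm{diag}(1,1,1,1,F)$. So the spaces $U\cap\ell(x)$ form a line bundle $\cK$ on
$C_U$, the cokernel $\cL$ of $\varphi_U$ is a line bundle on $C_U$, and
$\cK^{-1}\otimes\cL\cong\cO(C_U)|_{C_U}$. Since $V/(U+\ell(x))$ is dual to
$U\cap\ell(x)$, we have $\cL=\cK^{-1}$. Hence
\begin{equation}\label{eSquare}
\cK^{2}\cong\cO(-C_U)|_{C_U}\cong\omega_{C_U}^{-2}.
\end{equation}
The local form also shows that the map from $\cK^2$ through the conormal sheaf to
$\Omega_\Sigma|_{C_U}$ is the derivative of $\varphi_U$, which up to sign is
$k^2\mapsto\theta_x(k)$. Put
\[
\eta_U=\cL\otimes\omega_{C_U}^{-1}.
\]
Then $\eta_U^2$ is trivial. The bundle $\eta_U$ itself is not, since
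$H^0(\cL)=V/U$ has dimension $5$. So it defines a connected \'etale double cover
$\widetilde C_U\to C_U$. The isomorphism class of $(C_U,\eta_U)$ is clearly constant
on $W_0$-orbits, and the converse holds too.

\begin{lemma}\label{lReconstruct}
If $U,U^*$ are admissible and $(C_U,\eta_U)\cong(C_{U^*},\eta_{U^*})$, then
$U^*\in W_0\,U$.
\end{lemma}

\begin{proof}
The anticanonical embedding $\Sigma\subset\PP^5$ restricts to the canonical
embedding of $C_U$. The ideal of $C_U$ is generated by one quadric together with
the five Pfaffians defining $\Sigma$. The ideal of $\Sigma$ is prime, so no linear
syzygy involves the extra quadric. Thus the quadrics through $\Sigma$ form the
smallest space of quadrics that supports all linear syzygies of $C_U$, and $\Sigma$
is determined by $C_U$. The given isomorphism therefore extends to an automorphism
of $\Sigma$. Applying an element of $S_5$, we may assume that the two curves are
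equal and the two cokernels are isomorphic.

We have $H^1(\cO(-F_i))=0$, and $H^0(\cO(F_j-F_i))=0$ for $j\ne i$. So
$\mathrm{Hom}(\cO(F_i),\cL)$ is one-dimensional, spanned by the $i$-th component of
$\bigoplus\cO(F_i)\to\cL$. Since $U$ is the kernel of $V\to H^0(\cL)$, it follows
that $U^*=dU$, where $d$ acts on each $V_i$ by a nonzero scalar. For $u,u'\in U$ we
get $\omega(d^2u,u')=\omega(du,du')=0$, whence $d^2U=U$. So $U$ is the sum of
Lagrangian subspaces of the eigenspaces of $d^2$, and $\det\varphi_U$ factors
accordingly. As $C_U$ is integral, $d^2$ is a scalar, that is, $d\in W_0$.
\end{proof}

Fix a smooth dense open $W$-stable subset $Z^\circ\subset Z$ on which $W$ acts
freely and which consists of points $[\sum y_ic_i]$ with all $y_i\ne0$. Put
\begin{align*}
\cN&=\{([z],U)\in Z^\circ\times\LG(V): z\in U\},\\
\cC&=\{([z],U)\in\cN:\dim U\cap T_z\ge2\}.
\end{align*}
The fibre of $\cN$ over $[z]$ is $\LG(z^\perp/z)$, so $\cN$ is smooth and
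irreducible of dimension $14$. The subvariety $\cC$ is a prime divisor in $\cN$. It
is birational to the variety of flags $z\in L\subset U$ with $L\subset T_z$ and
$\dim L=2$. Both $\cN$ and $\cC$ are $W$-stable. We write $x_0\in M$ for the point
with $z\in\ell(x_0)$.

\begin{proposition}\label{pSingular}
For a general point of $\cC$, respectively $\cN$, the subspace $U$ is admissible and
$x_0$ is the only singular point of $C_U$. It is an ordinary cusp, respectively a
node.
\end{proposition}

\begin{proof}
Let $L=\langle z,\dot z\rangle$ be general, where
$z(s)=\sum y_i(s)c_i(\lambda(s))$ is an arc with $y_i(s)^2=g_s(\lambda_i(s))$ and
dots denote derivatives at $s=0$. Let $U$ be a general Lagrangian containing $L$.
Then $c_i,\dot c_i$ is a basis of $V_i$, and
\[
\dot z=\sum y_i(u_ic_i+\dot c_i),\qquad
u_i=\frac{\dot g(\lambda_i)+g'(\lambda_i)\dot\lambda_i}{2g(\lambda_i)} .
\]
For $\dot\lambda=0$ the map $(g,\dot g)\mapsto u\in\CC^5$ is dominant, because a
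quotient of two quadratic polynomials is determined by five of its values. So it is
dominant for general $\dot\lambda$, and we may regard $u$ as general once $\lambda$
and $\dot\lambda$ are fixed.

\smallskip
\emph{Step 1: away from $x_0$.} Use the coordinate $r_i\mapsto[r_ic_i+\dot c_i]$ on
$\PP(V_i)\setminus\{[c_i]\}$, and put $\one=(1,\dots,1)$. The points of $\PP(L)$
other than $[z]$ have all components nonzero, and they map to the line $u+\CC\one$
in $\CC^5\subset\prod\PP(V_i)$. For general $u$ this line misses the surface
$\Sigma$. Hence $L\cap\ell(x)=0$ for $x\ne x_0$. So the image of
$\ell(x)\cap L^\perp$ in $L^\perp/L$ defines a morphism
\[
\Sigma\setminus\{x_0\}\longrightarrow\LG(L^\perp/L),
\]
and $C_U\setminus\{x_0\}$ is the pull-back of the divisor of Lagrangians meeting
$U/L$. By Kleiman's theorem it is a smooth curve, along which
$\dim U\cap\ell(x)=1$.

\smallskip
\emph{Step 2: the quadratic term at $x_0$.} Put $e_i=y_ic_i$, and choose
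$f_i\in\CC\dot c_i$ with $\omega(e_i,f_i)=1$. Near $x_0$ the line $\pi_i(x)$ is
spanned by $e_i+t_i(x)f_i$, where $t_i(x_0)=0$. The cone over $Z$ consists of the
vectors $\sum a_i(e_i+t_if_i)$ with
\begin{equation}\label{eLocalZ}
\sum a_i^2\,dt_i=0,
\end{equation}
and $z$ is given by $a=\one$. For $\xi'\in T_{x_0}\Sigma$ put
$n(\xi')=(dt_i(\xi'))_i$. The map $n$ is injective and takes values in $\one^\perp$.
If $\xi$ is the tangent vector defined by $\dot\lambda$, then $\dot z$ has
$e$-coordinates $u$ and $f$-coordinates $n(\xi)$. So $U$ is the graph of a symmetric
matrix $S$ which is general subject to
\[
S\one=0,\qquad Su=n(\xi).
\]
Such an $S$ induces a nondegenerate form on $\CC^5/\CC\one$; in particular
$U\cap\ell(x_0)=\CC z$. The inverse form $N$ on $\one^\perp$ is general subject to
$Nn(\xi)=u \bmod \one$.

Let $T=\mathrm{diag}(t_i)$. The curve $C_U$ is defined by $\det(T-S)$. Up to a unit,
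this determinant equals the Schur complement $h(x)$, the critical value of
$a\mapsto a^{\top}(T(x)-S)a$ on the hyperplane $a_1=1$. The function $h$ vanishes to
second order at $x_0$, and its quadratic term has the polar form
\[
h_2(\xi',\xi'')=\tfrac12\sum_i\partial_{\xi'}\partial_{\xi''}t_i
+N\bigl(n(\xi'),n(\xi'')\bigr).
\]
Differentiating \eqref{eLocalZ} along the arc gives
$2\,u\cdot n(\xi')+\sum\partial_\xi\partial_{\xi'}t_i=0$, so $h_2(\xi,\xi')=0$ for all
$\xi'$. If $\xi'$ is independent of $\xi$, then $N(n(\xi'),n(\xi'))$ is subject to no
condition. Thus $h_2$ has rank one, with kernel $\CC\xi$.

\smallskip
\emph{Step 3: the cubic term at $x_0$.} Describe the arc by $x(s)$ and $a(s)$, and
rescale it so that $a_1(s)=1$. The vector $\rho(s)=(T(x(s))-S)a(s)$ is $O(s^2)$,
because $L\subset U$. So $a(s)$ differs from the critical point by $O(s^2)$, and
$h(x(s))=a^{\top}(T-S)a+O(s^4)$. By \eqref{eLocalZ},
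\[
\frac{d}{ds}\,a^{\top}(T-S)a=2\,\frac{da}{ds}\cdot\rho(s)
=2\,\omega(\dot z,z(s))+O(s^3).
\]
Therefore $h(x(s))=\frac13\omega(\dot z,\ddot z)s^3+O(s^4)$.

In a local parametrization of the cone over $Z$, the tensor
$\omega(\partial_jz,\partial_k\partial_lz)$ is symmetric, as one sees by
differentiating $\omega(\partial_jz,\partial_lz)=0$. If $\omega(\dot z,\ddot z)$
vanished for all arcs, this tensor would vanish. Then all second derivatives would
lie in $T_z^\perp=T_z$, and $Z$ would be a linear space, although it spans $\PP(V)$.
So $\omega(\dot z,\ddot z)\ne0$ in general, and $x_0$ is an ordinary cusp. The ample
divisor $C_U$ is connected and everywhere unibranch, hence integral.

\smallskip
Finally, admissibility and the condition that $C_U$ have geometric genus at least
$5$ are open, so they hold at a general point of $\cN$. There the only condition on
$S$ is $S\one=0$. Hence $N$ is general, $h_2$ is nondegenerate, and $x_0$ is a node.
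\end{proof}

Let $R_{5,1}$ be the moduli space of triples $(C,\eta,p)$, where $C$ is a smooth
curve of genus $5$, $\eta$ is a line bundle of order two and $p\in C$. It is
irreducible of dimension $13$.

\begin{corollary}\label{cDominant}
\begin{enumerate}
\item Normalizing $C_U$ and marking the point over the cusp gives a dominant map
$\cC\dashrightarrow R_{5,1}$.
\item For general $U\in\LG(V)$, every fibre of the degree four map
$\pi_5\colon C_U\to\PP(V_5)$ has at least three distinct points.
\end{enumerate}
\end{corollary}

\begin{proof}
A cuspidal curve is determined by its pointed normalization, and pull-back to the
normalization is bijective on torsion line bundles. Also $z$ is determined by $U$.
So the map in (1) is generically finite by Lemma \ref{lReconstruct}, and
$\dim\cC=13$.

The condition in (2) is open among admissible $U$, so we may check it at a general
point of $\cC$. There $\pi_5$ induces a cover $C\to\PP^1$ of degree four which is
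ramified at $p$. By (1) these covers depend on $13$ moduli. So they have at least
$16$ distinct branch points, and $16$ is the degree of the ramification divisor.
Thus each fibre contains at least three points, and $C\to C_U$ is bijective.
\end{proof}

\section{The Tetragonal Construction: Linear Algebra}\label{sTetragonal}

We use Donagi's theorem in the following form (\cite{Don}, \S 2.5; \cite{BL},
\S 12.8).

\begin{theorem}[Donagi]\label{tDonagi}
Let $\widetilde C\to C$ be a connected \'etale double cover of smooth curves, and
let $C\to\PP^1$ be a map of degree four with at least three points in every fibre.
The $16$ ways of lifting a fibre to $\widetilde C$ sweep out two curves
$\widetilde C_\pm$; two lifts lie on the same curve when they differ in an even
number of points. Passing to the complementary lift gives \'etale double covers
$\widetilde C_\pm\to C_\pm$ of smooth curves of degree four over $\PP^1$. When these
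are connected, $\Prym(\widetilde C_\pm/C_\pm)\cong\Prym(\widetilde C/C)$ as
principally polarized abelian varieties.
\end{theorem}

Let $U\in\LG(V)$ be general. For a general line $t\subset V_5$, the projection maps
$U\cap(V'\oplus t)$ isomorphically onto a Lagrangian subspace
\[
U_t\subset V'=R\otimes R'\otimes R''.
\]
Each of the three factors gives a family of Lagrangian subspaces of $V'$, such as
the spaces $r\otimes R'\otimes R''$ for $[r]\in\PP(R)$. The three families depend
only on $S_t$. By a \emph{frame} we mean the set of lines in $U_t$ that lie in some
member of one family. The frame belonging to $R$ is the fibre of $C_U$ over $t$.

\begin{lemma}\label{lFrames}
There is a quadratic form $Q_t$ on $U_t$, depending rationally on $t$, with an
orthonormal basis $e_1,\dots,e_4$ for which the following holds.
\begin{enumerate}
\item The frame of $R$ consists of the lines $\CC e_k$, and the curve swept out by
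the vectors $\pm e_k$ is birational to $\widetilde C_U$ over $C_U$.
\item The frames of $R'$ and $R''$ consist of the lines spanned by the unit vectors
$\frac12(\pm e_1\pm e_2\pm e_3\pm e_4)$, and the parity of the number of minus
signs tells the two frames apart.
\item Up to scalars, $Q_t$ is the only form for which each of the three frames is
orthogonal.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the equation of $C_U$ as $F(a,t)(\partial_a\wedge\partial_t)^2$, where $F$ is a
polynomial of degree four in $a$. For general $t$ it has distinct roots
$a_1,\dots,a_4$. In the notation of \eqref{eTensor}, let $(a_k,1)\otimes b_k$ span
the corresponding lines in $U_t$. As $U_t$ is isotropic, the $b_k$ are pairwise
orthogonal for $q$. As $C_U$ is transversal to the fibre, \eqref{eVertical} gives
$q(b_k)\ne0$. So the $b_k$ form a basis of $B$, and the four vectors form a basis of
$U_t$.

We make \eqref{eSquare} explicit. Let $k\in\cK$ have $V'$-component
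$(a,1)\otimes b$. By \eqref{eVertical}, $k^2$ goes to the conormal vector
$\pm(q(b)/F_a)\,dF$. The generator $dF$ of the conormal sheaf corresponds to
$(da\wedge dt)^2$, and adjunction identifies $da\wedge dt$ with $\pm F_a\partial_t$.
Up to a constant, \eqref{eSquare} is therefore
\[
k^2\longmapsto q(b)\,F_a(a,t)\,\partial_t^{\,2},
\]
and $\widetilde C_U$ is birational to the curve $q(b)F_a(a,t)=1$ in the total space
of $\cK$. Scale $b_k$ so that $q(b_k)=1/F_a(a_k,t)$, put $e_k=(a_k,1)\otimes b_k$,
and let $Q_t$ be the form with orthonormal basis $e_k$. This proves (1).

A vector $\sum v_ke_k\in R\otimes B$ lies in a member of the second or third family
if and only if the image of the associated map $R^\vee\to B$ is totally isotropic.
This means
\[
\sum_k\frac{v_k^2\,a_k^{\,j}}{F_a(a_k,t)}=0\qquad(j=0,1,2),
\]
which by Lagrange's formula is equivalent to $v_1^2=\dots=v_4^2$. For a nonzero
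solution the image is an isotropic plane. Changing the sign of $v_k$ reflects this
plane in $b_k$, and so moves it to the other ruling of the quadric $q=0$. This
proves (2).

If the three frames are orthogonal for a form $Q$, then $Q$ is diagonal in the basis
$e_k$, and $Q(e_i)+Q(e_j)=Q(e_k)+Q(e_l)$ whenever $\{i,j,k,l\}=\{1,2,3,4\}$. This
gives (3).
\end{proof}

\begin{proposition}\label{pInvariance}
For general $U\in\LG(V)$ and all $w\in W$, the Prym varieties of $(C_U,\eta_U)$ and
$(C_{wU},\eta_{wU})$ are isomorphic as principally polarized abelian varieties.
\end{proposition}

\begin{proof}
It is enough to treat the element $\tau$ of Proposition \ref{pTau}. Put
$U^*=\tau U$; this is again general. Corollary \ref{cDominant}(2) allows us to apply
Theorem \ref{tDonagi} to $\widetilde C_U\to C_U\to\PP(V_5)$. By Lemma
\ref{lFrames}, the unit vectors in the three frames of $U_t$ sweep out birational
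models of $\widetilde C_U$, $\widetilde C_+$ and $\widetilde C_-$.

The map $\tau$ takes $U_t$ to $U^*_{\tau(t)}$ and $S_t$ to $S_{\tau(t)}$, so it takes
frames to frames. Hence the irreducible curve $C_{U^*}$ is identified, compatibly
with the maps to $\PP(V_5)$, with one of $C_U,C_+,C_-$. Call it $C_1$, and let
$\widetilde C_1$ be its double cover. By Lemma \ref{lFrames}(3), the form of
$U^*_{\tau(t)}$ pulls back to $f(t)Q_t$ for a rational function $f$. So the double
covers $\widetilde C_{U^*}$ and $\widetilde C_1$ of $C_1$ differ by the twist with
$\sqrt{f(t)}$. Both are \'etale, and every fibre of $C_1\to\PP^1$ contains an
unramified point. Therefore $f$ has even order everywhere and is a square. Thus
$\widetilde C_{U^*}\cong\widetilde C_1$ over $C_1$, and Theorem \ref{tDonagi}
finishes the proof.
\end{proof}

\section{Applications to Moduli of Abelian Fourfolds}\label{sApplications}

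Let $P_4$ be the coarse moduli space of principally polarized abelian fourfolds $A$
together with a line in $\Lie A$. It has dimension $13$. We first identify $X_4$ and
$P_4$ with quotients of $\cN$ and $\cC$, and then draw the consequences.

\

\noindent\textbf{The Prym-canonical direction.} Let $(C,\eta,p)\in R_{5,1}$ with $C$
not hyperelliptic. Let $\widetilde C\to C$ be the double cover, $\iota$ its
involution, and $A$ its Prym variety. Since $|\omega_C\otimes\eta|$ has no base
points, the Abel--Prym map $\widetilde C\to A$ is an immersion. Its tangent line at
either point over $p$ is a line in $\Lie A$, the Prym-canonical image of $p$. This
defines
\[
\Psi\colon R_{5,1}\dashrightarrow P_4 .
\]

\begin{lemma}\label{lPsi}
$\Psi$ is dominant.
\end{lemma}

\begin{proof}
The closure of the image is irreducible, and it dominates $A_4$ because the Prym map
in genus $5$ is dominant (\cite{Bea77}). So it suffices to show that it contains the
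divisor of $P_4$ lying over the Jacobians.

Let $Y\subset\PP^3=\PP(\Lie JY)$ be a general canonical curve of genus $4$. Four
points $o_1,\dots,o_4$ of a general plane section move in a general pencil $g^1_4$.
By Recillas' theorem (\cite{Rec}; \cite{BL}, \S 12.7), the divisors of degree two
contained in members of this pencil form an \'etale double cover of a trigonal curve
of genus $5$. Its involution is residuation, its Prym variety is $JY$, and its
Abel--Prym map is the Abel map of $Y$ up to translation. The tangent direction at
$o_1+o_2$ lies on the secant $\overline{o_1o_2}$. It also lies on
$\overline{o_3o_4}$, since the class of $o_1+\dots+o_4$ is constant. So the point
$v=\overline{o_1o_2}\cap\overline{o_3o_4}$ is in the image of $\Psi$.

The six points of the plane section lie on a smooth conic, so $v\notin Y$.
Projection from $v$ maps $Y$ birationally onto its image: otherwise the image would
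be a conic or a cubic, and $Y$ would lie on a quadric cone or be hyperelliptic or
bielliptic. Hence only finitely many secants pass through $v$. The quadruples form a
three-dimensional family, so the points $v$ are dense in $\PP^3$.
\end{proof}

\noindent\textbf{The nodal and cuspidal loci.} Let $\Omega\subset\cN$ be the open set
on which $U$ is admissible and $C_U$ has a node or an ordinary cusp at $x_0$ and no
other singularity. By Proposition \ref{pSingular} it meets $\cC$. Blowing up $x_0$
gives over $\Omega$ a family of smooth curves $C$ of genus $5$, with a divisor $p+q$
lying over $x_0$. The pull-back of $\eta_U$ is nontrivial on the cuspidal members,
hence on all members. It defines a double cover $\widetilde C\to C$ with Prym variety
$A$. Choose points $\tilde p,\tilde q\in\widetilde C$ over $p,q$ which have the same
image in $\widetilde C_U$, and put
\[
\alpha=\tilde p-\tilde q-\iota\tilde p+\iota\tilde q\in A .
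\]
This is well defined up to sign, so $([z],U)\mapsto(A,\alpha)$ is a map
$\Phi\colon\Omega\to X_4$.

We need two facts about the Prym map from the moduli space $R_6$ of Prym curves of
genus $6$ to $A_5$.
\begin{itemize}
\item[(a)] It is generically finite of degree $27$ (\cite{DS}).
\item[(b)] Let $\overline R_6$ be the normal compactification by stable Prym curves,
and let $A_5'=A_5\sqcup X_4$ be Mumford's partial compactification (\cite{Mum}). The
Prym map extends to a morphism to $A_5'$ near each \'etale double cover of an
irreducible one-nodal curve whose pull-back to the normalization is connected. Its
value there is the pair $(A,\alpha)$ defined above (\cite{ABH}; see also
\cite{FGSV}, \cite{FV}).
\end{itemize}

\begin{proposition}\label{pBirational}
$\Phi$ induces a birational map $\cN/W\dashrightarrow X_4$, and the composition
$\cC\dashrightarrow R_{5,1}\dashrightarrow P_4$ induces a birational map
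$\cC/W\dashrightarrow P_4$.
\end{proposition}

\begin{proof}
Let $\widehat X_4$ be the coarse space of the blow-up of the universal abelian
variety along its zero section. It is normal, and its exceptional divisor is $P_4$.
Near a general point of $\cC$, the points $\tilde p$ and $\tilde q$ lie in one
coordinate disc, with coordinate $\zeta$. If $\mathbf w$ is a basis of the Prym
differentials, then $\alpha$ is represented by
\[
\int_{\tilde q}^{\tilde p}\mathbf w=\bigl(\zeta(\tilde p)-\zeta(\tilde q)\bigr)\,\mathbf v .
\]
Here $\mathbf v$ is holomorphic on the base, and on $\cC$ it equals
$(\mathbf w/d\zeta)(\tilde p)$, which is nonzero by Corollary \ref{cDominant}(1). So
the lift $\cN\dashrightarrow\widehat X_4$ of $\Phi$ is regular at the general point
of $\cC$, and there it is the composition in the statement. By Corollary
\ref{cDominant}(1) and Lemma \ref{lPsi} it maps $\cC$ dominantly to $P_4$. Its image
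is not contained in $P_4$, because $\tilde p\ne\tilde q$ at nearby general points of
$\cN$. Hence $\Phi$ is dominant, and so generically finite.

On $\Omega$ the point $[z]$ is determined by $U$. By Lemma \ref{lReconstruct}, the
map $\cN\dashrightarrow\overline R_6$ given by $(C_U,\eta_U)$ therefore has degree at
most $1920$ onto a prime divisor $\Delta$. By (b), the Prym map sends $\Delta$
dominantly to the boundary divisor $X_4\subset A_5'$. The local rings of these two
divisors form an extension of discrete valuation rings. Its residue degree is at most
the degree of the fraction fields, which is $27$ by (a). Thus
\[
\deg\Phi\le1920\cdot27=|W| .
\]

By (b), the map $\LG(V)\dashrightarrow A_5'$ is regular at $U$ for general
$([z],U)\in\cN$, with value $\Phi([z],U)$. So Proposition \ref{pInvariance} shows,
by continuity, that $\Phi$ is $W$-invariant. As $W$ acts freely on $\cN$, the induced
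map $\cN/W\dashrightarrow X_4$ has degree one.

We now have a birational map of normal varieties
$\cN/W\dashrightarrow\widehat X_4$ which sends the prime divisor $\cC/W$ dominantly
to the prime divisor $P_4$. It identifies their local rings, and hence their function
fields.
\end{proof}

\noindent\textbf{Rationality.} The space $V$, the form $\omega$, the variety $Z$ and
the birational map $M^m\dashrightarrow Z$ are defined over $\QQ$. So is the action of
$W$ on $M^m$, and therefore also its action on $\PP(V)$. We choose $Z^\circ$ over
$\QQ$. The maps of Proposition \ref{pBirational} are given by algebraic constructions
that commute with $\mathrm{Aut}(\CC)$, so they too are defined over $\QQ$.

\begin{proposition}\label{pNoName}
$\cN/W$ and $\cC/W$ are rational over $\QQ$.
\end{proposition}

\begin{proof}
By Proposition \ref{pCoble}, $K=\QQ(Z)^W$ is the function field of the moduli space
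of cubic surfaces. Sylvester's pentahedral form
$\sum_{i=1}^5\beta_iT_i^3=\sum_{i=1}^5T_i=0$ gives a birational map over $\QQ$ from
$\PP^4/S_5=\PP(1,2,3,4,5)$ to that space (\cite{Dol}, \S 9.4). So $K$ is purely
transcendental over $\QQ$.

The bundle $V\otimes\cO(1)$ on $Z^\circ$ is $W$-linearized, and so are its
subbundles with fibres $\CC z\subset T_z$. By Proposition \ref{pTau}, $\omega$ is an
equivariant form on it with values in a linearized line bundle. Since $W$ acts
freely, these data descend to $Z^\circ/W$; this is the no-name lemma. At the generic
point we obtain a symplectic $K$-vector space $V_K$ of dimension $10$, a line $z_K$
and a Lagrangian subspace $T_K\supset z_K$.

The generic fibre of $\cN/W$ is $\LG(z_K^\perp/z_K)$. The generic fibre of $\cC/W$ is
birational to the bundle with fibres $\LG(L^\perp/L)$ over $\PP(T_K/z_K)=\PP^3_K$.
Over any field, the Lagrangian Grassmannian of a symplectic vector space contains an
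affine space as a dense open subset. So both generic fibres are rational over $K$.
\end{proof}

Let $\EE$ denote the total space of the Hodge bundle over $\cA_4$, the stack of pairs
consisting of a principally polarized abelian fourfold and an invariant differential
form on it. We can now prove the main theorem.

\begin{theorem}\label{tMain}
The following are rational over $\QQ$:
\begin{enumerate}
\item the universal principally polarized abelian fourfold $X_4$;
\item the variety $P_4$, and the projectivized Hodge bundle over $A_4$;
\item the total space $\EE$ of the Hodge bundle: it has a dense open substack
isomorphic to an open subset of $\PP^{14}_\QQ$.
\end{enumerate}
In particular the stack $\cA_4$ is stably rational over $\QQ$.
\end{theorem}

\begin{proof}
For $X_4$ and $P_4$, combine Propositions \ref{pBirational} and \ref{pNoName}.

Over a dense open subset of $A_4$ the only automorphisms are $\pm1$. They act
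trivially on $\mathrm{End}(\Lie A)$, which therefore descends to a central simple
algebra $\mathcal D$ of degree four over $\QQ(A_4)$. The generic fibres of $P_4$ and of
the projectivized Hodge bundle are the Brauer--Severi varieties of $\mathcal D$ and of
its opposite algebra. The bundle $\Lie A\otimes\Lie A$ also descends, so
$\mathcal D\otimes\mathcal D$ is split and $\mathcal D\cong\mathcal D^{\mathrm{op}}$.
This proves (2).

Over the same open subset, the complement of the zero section in $\EE$ has trivial
stabilizers. It is a torsor under $\mathbb G_m/\{\pm1\}\cong\mathbb G_m$ over the
projectivized Hodge bundle. By Hilbert's Theorem 90 this torsor is generically
trivial, and (3) follows.
\end{proof}

\noindent\textbf{Arithmetic.} For a number field $k$, the sets $\cA_4(k_v)$ of
isomorphism classes carry natural topologies. Weak approximation means that
$\cA_4(k)$ is dense in $\prod_{v\in\mathcal S}\cA_4(k_v)$ for every finite set
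$\mathcal S$ of places (\cite{LS}, \S 4).

\begin{corollary}\label{cArithmetic}
\begin{enumerate}
\item The stack $\cA_4$ satisfies weak approximation over every number field.
\item Let $\mathcal S$ be a finite set of primes, and for each $p\in\mathcal S$ let a
principally polarized abelian fourfold over $\FF_p$ be given. Then there is a
principally polarized abelian fourfold over $\QQ$ which has good reduction at every
$p\in\mathcal S$ and reduces to the given ones.
\end{enumerate}
\end{corollary}

\begin{proof}
Weak approximation is a birational invariant of smooth irreducible stacks (\cite{LS},
\S 4.2), so it holds for $\EE$ by Theorem \ref{tMain}(3). The projection
$\EE(k_v)\to\cA_4(k_v)$ is continuous, and it is surjective because of the zero
section. This proves (1).

The stack $\cA_4$ is smooth over $\ZZ$. Hence the lifts to $\ZZ_p$ of a given point of
$\cA_4(\FF_p)$ form a non-empty open subset of $\cA_4(\QQ_p)$ (\cite{LS}, \S 4.2). Now
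(2) follows from (1).
\end{proof}

\begin{remark}\label{rCoarse}
The general fibres of $P_4\to A_4$ are projective spaces, but this map has no rational
section. Indeed, by a theorem of Shimura \cite{Shi}, the generic principally polarized
abelian variety of even dimension has no model over its field of moduli, so the
algebra $\mathcal D$ is not split. For this reason Theorem \ref{tMain} does not imply
that the coarse space $A_4$ is stably rational. Nor does it answer the question of
\cite{LS} on approximation for the coarse space.
\end{remark}

Table \ref{tSummary} collects the results in dimension four.

\begin{table}[ht]
\small
\begin{tabular}{|c||l|l|}\hline
Space & Known before & This article\\ \hline\hline
$X_4$ & unirational over $\CC$, \cite{Ver} & rational over $\QQ$\\ \hline
$P_4$, $\EE$ & unirational & rational over $\QQ$\\ \hline
$\cA_4$ & weak approximation open, \cite{LS} & stably rational, weak approximation\\ \hline
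$A_4$ & unirational over $\QQ$, \cite{Cle}, \cite{LS} & stable rationality not decided\\ \hline
\end{tabular}
\caption{Moduli of principally polarized abelian fourfolds}\label{tSummary}
\end{table}

\end{document}
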